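\documentclass[letter,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\EOL}{\textsc{End-of-Line}}

\begin{document}
\title{\bf A Quasi-Polynomial Lower Bound for 1/18-Well-Supported Nash Equilibria in Bimatrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an $\eps$-well-supported Nash equilibrium, each action that is played earns within $\eps$ of a best response. For bimatrix games with payoffs in $[0,1]$, Deligkas, Fasoulakis and Markakis compute one in polynomial time for every $\eps>1/2$. Under the exponential-time hypothesis for PPAD, Rubinstein showed that quasi-polynomial time is necessary for some tiny, unspecified $\eps$. We prove that this lower bound already holds for $\eps=1/18$, with a running time that essentially matches exhaustive search. The reduction is direct and uses no probabilistically checkable proofs and no Brouwer function. The players follow an \EOL{} path, of which each action reveals one line of a bivariate polynomial, and each player is rewarded for exposing the other's mistakes.
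\end{abstract}

\section{Introduction}
Computing a Nash equilibrium is PPAD-complete, even with two players \cite{DGP09,CDT09}. This raises the question of how well an equilibrium can be approximated in polynomial time. There are two standard ways to measure the error, for payoffs in $[0,1]$. An $\eps$-Nash equilibrium bounds the average loss of each player relative to a best response. An $\eps$-well-supported Nash equilibrium ($\eps$-WSNE) bounds the loss of every action in her support.

For well-supported equilibria, the first polynomial-time guarantee was $2/3$ \cite{KS10}. It was lowered to $0.6608$ \cite{FGSS16}, to $0.6528$ \cite{CDFFJS19}, and then to $1/2+\delta$ by Deligkas, Fasoulakis and Markakis \cite{DFM23}; see \cite{Liu26} on the endpoint $1/2$. For $\eps$-Nash equilibria, a guarantee of about $0.3095$ was obtained recently \cite{LL26}. For every constant $\eps>0$, both problems can be solved in time $n^{O(\log n)}$ in $n\times n$ games \cite{LMM03,KS10}.

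Much less is known quantitatively on the negative side. Rubinstein \cite{Rub16} proved that time $n^{\log^{1-o(1)}n}$ is necessary for \emph{some} constant $\eps>0$, assuming the exponential-time hypothesis for PPAD. His proof combines a high-dimensional Brouwer function with holographic proofs, and the constant that results is extremely small and unspecified. The same lower bound follows from the PCP-for-PPAD conjecture \cite{BPR16}, a proof of which was recently announced \cite{OAI26}, again with an unspecified constant. These results exclude an approximation scheme, but they do not exclude any stated guarantee. Closing the gap between the algorithms and the lower bound is the first open problem in \cite{DFM23}.

\subsection{Our contribution}
We bring the lower bound to within a factor of nine of $1/2$. We do not determine the exact threshold.

\paragraph{\bf The lower bound (main result).}
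We reduce \EOL{} instances of size $N$ to finding a $\frac1{18}$-WSNE in a game with $2^{O(\sqrt N\log N)}$ actions (Theorem~\ref{thm:main}). Under the exponential-time hypothesis for PPAD, finding a $\frac1{18}$-WSNE therefore takes time $n^{\log^{1-o(1)}n}$ (Corollary~\ref{cor:main}). To our knowledge, no explicit constant has previously been published for the problem of finding an arbitrary $\eps$-WSNE of a bimatrix game.

\paragraph{\bf A reduction without PCPs.}
The constant is large because we avoid the steps in which earlier reductions lose it. In place of a Brouwer function we use a discrete \emph{path game} with a handful of payoff values. In place of a PCP we use the opponent. A PCP makes a single violated constraint visible to a random test, but a player who is paid for finding the violation can simply point at it. The only outside algorithm we use is polynomial factorization. Since an $\frac{\eps^2}{8}$-Nash equilibrium can be converted into an $\eps$-WSNE \cite{CDT09}, this also gives a short proof of Rubinstein's theorem.

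\subsection{Further related work}
Explicit constants were known for other problems. Deciding whether an approximate equilibrium with additional properties exists requires quasi-polynomial time for $\eps<1/8$ under ETH \cite{DFS18}. In polymatrix games, $\eps$-WSNE is PPAD-hard for $\eps<1/3$ \cite{DFHM24}. Hardness amplification with a larger constant number of players is studied in \cite{DLWZ26}, and the regime $\eps=o(1)$ in \cite{Gol26}. For communication lower bounds, see \cite{BR17,GR18}.

Several of our ingredients have well-known antecedents. Letting each action hold about $\sqrt N$ symbols of an $N$-bit object is birthday repetition \cite{AIM14,BPR16}. Our lists of tests extend the hide-and-seek games of \cite{Alt94,DGP09,BPR16}, with challenges in the spirit of refereed games \cite{FK97}. Moving forward on a path and backward beside it is the idea of Hirsch, Papadimitriou and Vavasis \cite{HPV89}. Lemma~\ref{lem:local} is reversible computation in the style of Bennett \cite{Ben73}. The proof of Lemma~\ref{lem:decode} follows the interpolation and Hensel lifting method of Arora and Sudan \cite{AS03} and of \cite{HKSS23}; interpolating through a small set of lines also appears in \cite{HKKSS26}. We need a version in which an adversary chooses the distribution of the lines, so we prove it in full.

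\section{Preliminaries}
A bimatrix game $(R,C)$ has payoffs $R(a,b)$ and $C(a,b)$ for the \emph{row} and \emph{column} player. An action is \emph{supported} if it is played with positive probability. Its \emph{regret} is the best-response payoff against the opponent's mixed strategy minus its own payoff. A profile $(\x,\y)$ is an $\eps$-WSNE if every supported action has regret at most $\eps$.

\medskip\noindent{\bf End-of-Line.}
An instance consists of circuits $S,P:\{0,1\}^m\to\{0,1\}^m$ of fan-in two with $P(0)=0\ne S(0)$. Its size $N$ is $m$ plus the number of gates. A solution is a string $u$ with $P(S(u))\neq u$, or a string $u\ne0$ with $S(P(u))\ne u$. The \emph{exponential-time hypothesis for PPAD} \cite{BPR16,Rub16} says that this problem requires time $2^{\widetilde\Omega(N)}$.

We first rewrite the instance so that each step changes one bit and each error is local.

\begin{lemma}\label{lem:local}
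In polynomial time we can construct $M=O(N)$ Boolean \emph{cells} and a period $4\le T=O(N)$, and for each \emph{time} $\tau\in\mathbb Z_T$ a cell $i(\tau)$ and a system $\Sigma_\tau$ of constraints on at most three cells each, with the following property. Let $\Gamma$ be the directed graph whose vertices are the pairs $(\tau,w)$ such that $w\in\{0,1\}^M$ satisfies $\Sigma_\tau$, with an edge from $(\tau,w)$ to $(\tau+1,w')$ whenever $w$ and $w'$ agree outside $i(\tau)$. Then all in-degrees and out-degrees are at most one. There is a known vertex $s$ with an outgoing edge $e_0$ and no incoming edge. Every other vertex that lacks an incoming or an outgoing edge contains a solution of the instance.
\end{lemma}
\begin{proof}
The cells are two $m$-bit registers $u$ and $v$, one cell per gate, and a dummy cell. The gates of $S$ read $u$ and those of $P$ read $v$. A \emph{rule} defines one cell as a function of at most two others. Each system consists of a free register and a sequence of rules, each reading only the free register and cells defined by earlier rules. All remaining cells must be $0$. A solution is thus determined by the free register. Appending a rule, or deleting the last rule, induces a bijection between solutions that changes only the cell defined by that rule. This cell is $i(\tau)$. The systems follow one another cyclically:
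\begin{enumerate}
\item Start with $u$ free and no rules. Append, one at a time, the gates of $S$, the rules that copy the output of $S$ to $v$, and the gates of $P$.
\item In a single step, with $i(\tau)$ the dummy cell, switch to the system with $v$ free whose rules are the gates of $P$, the rules that copy the output of $P$ to $u$, and the gates of $S$.
\item Delete these rules one at a time, from last to first.
\item Append the rules $u_j=v_j$. The result has the same solutions as the system with $u$ free and rules $v_j=u_j$. Delete those rules one at a time.
\end{enumerate}
Only Step 2 is not a bijection. A vertex just before it has an outgoing edge if and only if $P(S(u))=u$. A vertex just after it has an incoming edge if and only if $S(P(v))=v$. Take $s$ to be the vertex just after Step 2 with $v=0$.
\end{proof}

A vertex other than $s$ that lacks an incoming or an outgoing edge is an \emph{end}. Note that $\Gamma$ has no cycle of length less than four.

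\medskip\noindent{\bf Views.}
Let $h=\lceil\sqrt M\rceil$ and $d=2h$. Let $k$ be a positive integer, $q>2k^2d$ a prime, and $\F=\F_q$. Identify the cells with the points of $\{0,\dots,h-1\}^2\subseteq\F^2$, constraining any extra cells to be $0$. Identify $w$ with its interpolating polynomial $W\in\F[X,Y]$ of degree less than $h$ in each variable. An edge then leads from $(\tau,W)$ to $(\tau+1,W+\sigma E_\tau)$, where $\sigma\in\{-1,0,1\}$ and $E_\tau$ interpolates the indicator of $i(\tau)$.

A \emph{view} is a triple $(\tau,\ell,g)$, where $\ell$ is a line in $\F^2$ and $g$ is a polynomial of degree at most $d$ on $\ell$. It is a view \emph{of} $(\tau,W)$ if $g=W|_\ell$. Two views \emph{match} if they have the same time, their lines have exactly one common point, and their polynomials agree there.

\medskip\noindent{\bf Tests.}
There are three kinds of \emph{test}, each described by $O(k^2d\log q+\log T)$ bits.
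\begin{itemize}
\item A \emph{point test} is a set of at most $2kd$ points. It \emph{hits} the views whose line contains one of them.
\item A \emph{validity test} is a time $\tau$ and at most three lines $\ell_j$, each with a polynomial $g_j$ of degree at most $d$. We require that either some $\ell_j$ is axis-parallel and $\deg g_j\ge h$, or there are cells $p_j\in\ell_j$ whose values $g_j(p_j)$ are not all Boolean or violate a constraint of $\Sigma_\tau$. The test hits a view of time $\tau$ that agrees with each $g_j$ at all points that its line shares with $\ell_j$.
\item A \emph{curve test} is a line $\ell$, parametrized by $t$, and a polynomial $G(t,Z)$ of degree at most $kd$ in $t$ and at most $k$ in $Z$. We require that $G(t,g(t))\not\equiv0$ for every $g$ of degree at most $d$. The test hits a view if, at every point $t$ that the view's line shares with $\ell$, the view's value $z$ satisfies $G(t,z)=0$.
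\end{itemize}

\begin{lemma}\label{lem:tests}
Let $W\ne W'$ be polynomials of total degree at most $d$.
\begin{enumerate}
\item If $(\tau,W)$ is a vertex, then any fixed test hits its view on a uniformly random line with probability at most $3kd/q$.
\item If $(\tau,W)$ is not a vertex, then some test hits all of its views.
\item Some test hits all common views of $(\tau,W)$ and $(\tau,W')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In a validity test of time $\tau$, some $g_j$ differs from $W|_{\ell_j}$. In a curve test, $G(t,W|_\ell(t))$ is a nonzero polynomial of degree at most $2kd$. So, for any test, the view is hit only if its line contains one of at most $2kd$ fixed points or has one fixed direction. Each of these events has probability at most $1/q$.

(2) If $W$ has degree at least $h$ in one variable, then so does its restriction to some axis-parallel line, because $q>d$. Otherwise at most three cells have values that are non-Boolean or violate a constraint. In both cases, restrictions of $W$ form a validity test.

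(3) The polynomial $W-W'$ vanishes on at most $d$ lines. Take one point from each.
\end{proof}

The next lemma says that if no test hits much mass, then almost all matches come from a few vertices of $\Gamma$. It is proved in Section~\ref{sec:decode}.

\begin{lemma}\label{lem:decode}
Let $0<\gamma<1/2$ be rational and let $k=\lceil103/\gamma\rceil$. Let $\mu$ be a measure on views, of total mass at most $1$, such that every test hits mass at most $\eta=\gamma^2/(k+1)$. Then there is a set $\Lambda$ of at most $k/\gamma$ vertices such that the pairs of views that match, but are not both views of a single member of $\Lambda$, have $\mu\times\mu$-mass at most $7\gamma$. The set can be computed in time polynomial in $N$, $q$, $k$ and the size of $\mu$.
\end{lemma}

\section{The reduction}
We begin with an exponentially large game, the \emph{path game}, which the reduction will simulate. The column player has an action $A_v$ for every vertex $v$ of $\Gamma$. The row player has a forward action $F_e$ and a backward action $B_e$ for every edge $e$. There are also default actions $D_r,D_c$, and junk actions $F_\bot,B_\bot,A_\bot$ that are attached to no edge or vertex. The payoffs $(R^\circ,C^\circ)$ are as follows.

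\begin{center}
\begin{tabular}{c|cccc}
 & $A_{\mathrm{tail}(e)}$ & $A_{\mathrm{head}(e)}$ & any other $A$ & $D_c$\\\hline
$F_e$ & $(98,84)$ & $(66,108)$ & $(0,0)$ & $(104,69)$ if $e=e_0$, otherwise $(0,69)$\\
$B_e$ & $(0,108)$ & $(80,84)$ & $(0,0)$ & $(84,69)$\\
$F_\bot$ & & & $(0,0)$ & $(0,69)$\\
$B_\bot$ & & & $(0,0)$ & $(84,69)$\\
$D_r$ & & & $(41,0)$ & $(41,69)$
\end{tabular}
\end{center}

Fix a sufficiently small absolute rational constant $\gamma>0$. Put
\[
k=\lceil 103/\gamma\rceil,\qquad K=\lceil1/\gamma\rceil,\qquad L=\lceil 36(k/\gamma+1)^2/\gamma\rceil,
\]
and let $q$ be the least prime that is at least $6kdL^K/\gamma$. Thus $q=O(\sqrt N)$.

\begin{tcolorbox}[title={The game $(R,C)$}]
{\bf 1. Actions.} An action consists of a \emph{move} and a \emph{list} of $L^K$ tests. A column move is $D_c$ or a view. A row move is $D_r$, or a label $F$ or $B$ together with a \emph{tail view} $(\tau,\ell,g)$ and some $\sigma\in\{-1,0,1\}$. Its \emph{head view} is $(\tau+1,\ell,g+\sigma E_\tau|_\ell)$.

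\medskip
{\bf 2. Base payoffs.} Read an entry of the table, using the label of the row move. A column view counts as $A_{\mathrm{tail}(e)}$ if it matches the tail view, as $A_{\mathrm{head}(e)}$ if it matches the head view, and as any other $A$ otherwise. A row move counts as being on $e_0$ if its tail view is a view of $s$ and its $\sigma$ is that of $e_0$. If the entry is $(\alpha,\beta)$, put $\bar R=(12+\alpha)/180$ and $\bar C=\beta/180$.

\medskip
{\bf 3. Strength.} A test hits an action if it hits one of its views. The \emph{strength} of a list against an action is $1-j/K$, where $j\in\{0,\dots,K-1\}$ is least such that one of the first $L^{j+1}$ tests hits the action. It is $0$ if no test hits.

\medskip
{\bf 4. Payoffs.} Let $r$ be the strength of the row player's list against the column action, and $r'$ that of the column player's list against the row action. Then
\[
R=\begin{cases}0&\text{if } r'>0,\\ r+(1-r)\bar R&\text{otherwise,}\end{cases}
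\qquad
C=\begin{cases}0&\text{if } r>0,\\ r'+(1-r')\bar C&\text{otherwise.}\end{cases}
\]
\end{tcolorbox}

\begin{theorem}\label{thm:main}
Given an \EOL{} instance of size $N$, the game $(R,C)$ has payoffs in $[0,1]$, has $2^{O(\sqrt N\log N)}$ actions, and can be constructed deterministically in time $2^{O(\sqrt N\log N)}$. From any rational $\frac1{18}$-WSNE, a solution of the instance can be computed in time polynomial in the sizes of the game and of the profile.
\end{theorem}

\begin{corollary}\label{cor:main}
Under the exponential-time hypothesis for PPAD, there is no $c>0$ for which a $\frac1{18}$-WSNE of an $n\times n$ game can be found in time $n^{O(\log^{1-c}n)}$.
\end{corollary}
\begin{proof}
We may assume $c<1$. Duplicating actions makes the game square. With $\log n=O(\sqrt N\log N)$, such an algorithm would solve \EOL{} in time $2^{O(N^{1-c/3})}$.
\end{proof}

Before proving Theorem~\ref{thm:main}, we describe the roles of the three parts of the construction.
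\begin{itemize}
\item {\bf The path game has equilibria only at ends.} The default $D_c$ confines the column player to at most two adjacent vertices. When $D_c$ is unused, the row player prefers $F$ and the players chase each other forward. When $D_c$ is used heavily, she prefers $B$ and they are pulled back towards $s$. A mixture of $F$ and $B$ could stand still, but it pays the column player too well for $D_c$ to be played.
\item {\bf Tests expose cheating.} A player can fake matches by using few lines, or by using a polynomial that is not a vertex. The opponent can then hit her with a short list and gain the maximum payoff. Honest play on a random line is almost never hit. The strength is graded so that one list is nearly as good as every other list against almost every action.
\item {\bf Cheating cannot be widespread.} We cannot eliminate it, because $1/18$ is too large an error. However, a cheater earns something only when the opponent fails to hit her, and such failures cost the opponent. This limits cheating to less than a third of the mass, and the path game has enough slack to absorb that.
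\end{itemize}

\subsection{Proof of Theorem~\ref{thm:main}}
A view or a test takes $O(\sqrt N\log N)$ bits, and lists have constant length. The requirement on a curve test can be checked by trying all $q^{d+1}$ polynomials $g$. This gives the bounds on size and construction time. We turn to the path game.

\begin{lemma}\label{lem:path}
Consider a profile of the path game in which every supported row has regret less than $13$ and every supported column has regret less than $15$. Then $A_v$ is supported for some end $v$.
\end{lemma}
\begin{proof}
The action $D_c$ earns $69$, so every supported column earns more than $54=108/2$. Hence $A_\bot$ is not supported, and if $A_v$ is supported then the row player puts mass more than $1/2$ on edges at $v$. Let $V$ be the set of such vertices. Any two of them share an edge, so $|V|\le2$. If $V$ were empty, the column player would play $D_c$ alone and the row player $F_{e_0}$ alone. Then $A_{\mathrm{head}(e_0)}$ would earn $108$, which is impossible.

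Suppose that $V$ contains no end. Then there is an edge $e=(p,p')$ with $V=\{p\}$ or $V=\{p,p'\}$. Let $y_0,y_1,z$ be the probabilities of $A_p,A_{p'},D_c$, so that $y_0+y_1+z=1$. If $p\ne s$, let $e^-$ be the edge into $p$. If $y_1>0$, let $e^+$ be the edge out of $p'$. Call the edges at vertices of $V$ \emph{near}. The payoffs of the row player are
\[
\begin{array}{lll}
F_{e^-}:\ 66y_0, & F_e:\ 98y_0+66y_1, & F_{e^+}:\ 98y_1,\\[2pt]
B_{e^-}:\ 80y_0+84z,\qquad & B_e:\ 80y_1+84z,\qquad & D_r:\ 41.
\end{array}
\]
Every other $B$ earns $84z$ and every other $F$ earns $0$. In addition, $F_{e_0}$ earns an extra $104z$. Let $f$ be the best-response payoff and $\bar y=\max\{y_0,y_1\}\ge(1-z)/2$. We establish four facts.

\medskip\noindent
\emph{(a) Neither $D_r$ nor any action earning at most $84z$ is supported.}
If $p=s$, then $f\ge98y_0+66y_1+104z\ge\max\{66,\,84z+20\}$. Otherwise $f-84z\ge\max\{80\bar y,20z\}\ge40/3$. Moreover, averaging $F_e,B_e,B_{e^-}$ with weights $0.35,0.4,0.25$ gives $f\ge54.3y_0+55.1y_1+54.6z>41+13$.

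\medskip\noindent
\emph{(b) If $e_0$ is not near, then $F_{e_0}$ and a near $F$ are not both supported.}
A near $F$ earns at most $164\bar y$, the action $F_{e_0}$ earns $104z$, and $f\ge80\bar y+84z$. The average of the two regrets, with weights $0.32$ and $0.68$, is therefore at least $27.52\bar y+13.28z>13$.

\medskip\noindent
\emph{(c) If $F_{e^+}$ is supported, then no action on $e^-$ is supported.}
Note that $e^+\ne e_0$. Comparing $F_{e^+}$ with $F_e$ and with $B_e$ gives
\[
98y_0<13+32y_1\qquad\text{and}\qquad84z<13+18y_1 .
\]
Since $y_0+y_1+z=1$, these force $y_1>0.46$. Substituting the two bounds, $B_e$ beats $B_{e^-}$ by
\[
80(y_1-y_0)>53.8y_1-10.7>13 .
\]
Even if $e^-=e_0$, it beats $F_{e^-}$ by at least
\[
80y_1-66y_0-20z>54.1y_1-11.86>13 .
\]

\noindent
\emph{(d) If $z=0$, then only $F_e$ and $F_{e^+}$ can be supported.}
Here $f\ge\max\{98-32y_1,\,98y_1\}\ge73.5$ and $f\ge98\bar y$. Every $B$ earns at most $80\bar y$, so its regret is at least $\frac{18}{98}f\ge13.5$. The action $F_e$ beats $F_{e^-}$ by at least $32$. The remaining actions are excluded by (a).

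\medskip
Suppose first that some near $F$ is supported. By (a) and (b), all supported rows are on near edges, and $B_{e^+}$ is not among them. By (c), these edges all contain $p$ or all contain $p'$. The column action at that vertex earns at least $84=69+15$, so $D_c$ is not supported and $z=0$. Let $\xi$ be the probability of $F_e$. By (d), the supported action $A_p$ earns $84\xi$, while $A_{p'}$ earns at least $108\xi$.

Suppose next that no near $F$ is supported. Let $v=p'$ if $y_1>0$, and $v=p$ otherwise. By (a), the backward action on the edge out of $v$ is not supported. So $A_v$ earns $84\xi$, where $\xi$ is the probability of the backward action on the edge into $v$, and $\xi=0$ if $v=s$. If $\xi>0$, the column action at the tail of that edge earns at least $108\xi$.

In both cases a supported column earns at most $7/9$ of the best-response payoff, which is at least $69$. Its regret is at least $\frac29\cdot69>15$, a contradiction.
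\end{proof}

From now on, $\eps=1/18=10/180$ and $(\x,\y)$ is an $\eps$-WSNE of $(R,C)$. In the rest of this section, $O(\cdot)$ hides constants that are independent of $\gamma$ and of the instance.

Build a list $\lambda_\y$ greedily: each test hits as much $\y$-mass as possible among the actions missed by the earlier tests. Let $\rho(b)$ be the strength of $\lambda_\y$ against the column action $b$. Define $\lambda_\x$, and $\rho(a)$ for row actions $a$, in the same way. Call an action \emph{tame} if $\rho<1$, and put
\[
c_\x=\E_{a\sim\x}\,\rho(a),\qquad c_\y=\E_{b\sim\y}\,\rho(b).
\]

\begin{lemma}\label{lem:greedy}
Every test hits tame actions of $\y$-mass at most $1/L$. If $r(b)$ denotes the strength of an arbitrary list against $b$, then $\E_{b\sim\y}(r(b)-\rho(b))_+\le2\gamma$. The same statements hold for $\x$.
\end{lemma}
\begin{proof}
The masses gained by successive greedy tests do not increase, and they sum to at most $1$. So any test hits mass at most $1/t$ among the actions missed by the first $t$ greedy tests. Taking $t=L$ proves the first claim. If $r(b)>\rho(b)+1/K$, then for some $j\le K-2$ the action $b$ is hit by one of the first $L^{j+1}$ tests of the list, but by none of the first $L^{j+2}$ tests of $\lambda_\y$. For each $j$, such actions have mass at most $1/L$. The expectation is thus at most $1/K+K/L\le2\gamma$.
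\end{proof}

Next we translate the profile into the path game. Let $\mu$ be the average of three measures: the tail views and the head views of tame actions, weighted by $\x$, and the views of tame actions, weighted by $\y$. Every test hits $\mu$-mass at most $1/L\le\gamma^2/(k+1)$. Let $\Lambda$ be the set given by Lemma~\ref{lem:decode}, with $s$ added.

A \emph{candidate} for a column action is a member of $\Lambda$ of which its view is a view. A candidate for a row action is a triple $(\tau,W,\sigma)$ with the action's $\sigma$, such that its tail view is a view of $(\tau,W)$, and at least one of $(\tau,W)$ and $(\tau+1,W+\sigma E_\tau)$ lies in $\Lambda$. The triple is an edge of $\Gamma$ exactly when both pairs are vertices. An action is \emph{exceptional} if it has two candidates, or a candidate triple that is not an edge.

Each action gets a \emph{type} $\theta$, which is an action of the path game. A default move has the corresponding default type. A non-exceptional action with candidate $v$ or $e$ has type $A_v$, $F_e$ or $B_e$, according to its label. Every other action has the junk type with its label. Put
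\[
\hat R(a,b)=\frac{12+R^\circ(\theta(a),\theta(b))}{180},\qquad
\hat C(a,b)=\frac{C^\circ(\theta(a),\theta(b))}{180}.
\]

\begin{lemma}\label{lem:types}
The pairs of tame actions with $\bar R>\hat R$ or $\bar C>\hat C$ have $\x\times\y$-mass $O(\gamma)$.
\end{lemma}
\begin{proof}
At most $6|\Lambda|$ triples occur as candidates. By Lemma~\ref{lem:tests}(2) and (3), the exceptional actions of either player are covered by $36|\Lambda|^2$ tests. By Lemma~\ref{lem:greedy}, the tame ones among them have mass at most $36|\Lambda|^2/L\le\gamma$. By Lemma~\ref{lem:decode}, the tame pairs with a match that does not come from a single member of $\Lambda$ have mass at most $9\cdot7\gamma$.

Consider any other tame pair. If the column view matches the tail or head view, then the types are on a vertex $v$ and on an edge with that tail or head $v$, so $(\bar R,\bar C)=(\hat R,\hat C)$. If there is a column view but no match, the base payoffs come from the column ``any other $A$'', which is entrywise the smallest of the three $A$-columns. Finally, a row move that counts as being on $e_0$ has candidate $e_0$, since $s\in\Lambda$. This settles the case of $D_c$.
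\end{proof}

Let $\x^\circ$ be the measure that gives weight $\x(a)(1-\rho(a))$ to $\theta(a)$, summed over $a$. Its total mass is $1-c_\x$. Define $\y^\circ$ similarly. Let $f_r$ be the best payoff against $\y^\circ$ in the matrix $(12+R^\circ)/180$, and $f_c$ the best payoff against $\x^\circ$ in the matrix $C^\circ/180$. The default actions give
\begin{equation}\label{eq:default}
f_r\ge\tfrac{53}{180}(1-c_\y),\qquad f_c\ge\tfrac{69}{180}(1-c_\x).
\end{equation}

\begin{lemma}\label{lem:deviate}
Every supported row of $(R,C)$ earns at least $c_\y+f_r-\eps-2\gamma$. Every supported column earns at least $c_\x+f_c-\eps-2\gamma$.
\end{lemma}
\begin{proof}
Junk actions are weakly dominated, so $f_r$ is attained by $D_r$ or by an action on an edge $e$. Let the row player use the list $\lambda_\y$. In the first case she plays $D_r$, which is never hit, and earns $c_\y+f_r$. In the second case she plays the same label, the $\sigma$ of $e$, and the view of $\mathrm{tail}(e)$ on a uniformly random line.

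Fix a column action $b$. By Lemma~\ref{lem:tests}(1), its list hits her with probability at most $6kdL^K/q\le\gamma$. Her line has the same direction as that of $b$ with probability at most $\gamma$. Outside these events, every match predicted by $\theta(b)$ occurs, so her base payoff is at least the value given by the path game. Her expected payoff is therefore at least $c_\y+f_r-2\gamma$, and supported rows are within $\eps$ of this. The column player is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:wild}
We have $c_\x\le0.331$ and $c_\y\le0.23$.
\end{lemma}
\begin{proof}
Inspection of the table shows that all base payoffs satisfy
\begin{equation}\label{eq:frontier}
\bar R+\bar C\le\tfrac{194}{180},\qquad \bar R\le\tfrac65(1-\bar C),\qquad \bar C\le\tfrac65(1-\bar R).
\end{equation}
In particular $R+C\le194/180$. Adding the two bounds of Lemma~\ref{lem:deviate} and using \eqref{eq:default} gives
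\[
127c_\y+111c_\x\le92+O(\gamma).
\]
So at least one of $c_\x,c_\y$ is at most $0.4$.

Suppose that $c_\y\le0.4$. Let $t\ge1-c_\y\ge0.6$ be the $\y$-mass of the tame columns. The other columns contribute at most $1-t$ to any payoff. By Lemma~\ref{lem:deviate} and \eqref{eq:default}, every supported row $a$ therefore satisfies
\begin{equation}\label{eq:fed}
\sum_{b\text{ tame}}\y(b)R(a,b)\ \ge\ \tfrac{53}{180}\,t-\eps-2\gamma .
\end{equation}
We claim that for every pair $(a,b)$,
\begin{equation}\label{eq:key}
C+\tfrac56\rho(a)R\ \le\ \rho(a)+(1-\rho(a))\bar C+(r'-\rho(a))_+ .
\end{equation}
If $r'>0$, then $R=0$ and $C\le r'+(1-r')\bar C$, which suffices. If $r'=0<r$, then $C=0$ and $R\le1$. If $r=r'=0$, the claim follows from \eqref{eq:frontier}.

Sum \eqref{eq:key} with weights $\x(a)\y(b)$ over all $a$ and all tame $b$. By Lemmas~\ref{lem:greedy} and~\ref{lem:types}, the right side is at most $t(c_\x+f_c)+O(\gamma)$. By Lemma~\ref{lem:deviate} and \eqref{eq:fed}, the left side is at least
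\[
t(c_\x+f_c-\eps)+\tfrac56\,c_\x\left(\tfrac{53}{180}\,t-\eps\right)-O(\gamma).
\]
Comparing the two gives
\[
c_\x\le\frac{12}{53-10/t}+O(\gamma)\le0.3303+O(\gamma).
\]
With the players exchanged, the same argument shows that $c_\x\le0.4$ implies
\[
c_\y\le\frac{12}{69-10/0.6}+O(\gamma)\le0.2294+O(\gamma).
\]
For small $\gamma$, each conclusion implies the hypothesis of the other statement. Hence both conclusions hold.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. Call a tame row $a$ \emph{bad} if the tame columns with $\bar R>\hat R$ have $\y$-mass more than $\sqrt\gamma$. Define bad columns similarly, using $\bar C>\hat C$. By Lemma~\ref{lem:types}, the bad actions of each player have mass $O(\sqrt\gamma)$. We always have
\[
R(a,b)\le\rho(b)+(1-\rho(b))\bar R(a,b)+(r-\rho(b))_+ .
\]
By Lemma~\ref{lem:greedy}, a tame row $a$ that is not bad thus earns at most
\[
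c_\y+\sum_b\y(b)(1-\rho(b))\hat R(a,b)+O(\sqrt\gamma).
\]
If $a$ is supported, comparing with Lemma~\ref{lem:deviate} shows that $\theta(a)$ has regret at most $10+O(\sqrt\gamma)$ against the measure $\y^\circ$, in the units of the table. The same holds for columns against $\x^\circ$.

Remove the contributions of bad actions from $\x^\circ$ and $\y^\circ$, and normalize both measures. By Lemma~\ref{lem:wild}, we obtain a profile of the path game in which supported rows and supported columns have regret at most
\[
\frac{10}{0.77}+O(\sqrt\gamma)<13\qquad\text{and}\qquad\frac{10}{0.669}+O(\sqrt\gamma)<15,
\]
respectively, once $\gamma$ is a small enough absolute constant. By Lemma~\ref{lem:path}, some type $A_v$ occurs with $v$ an end, and this $v$ lies in $\Lambda$. The greedy lists, $\mu$ and $\Lambda$ can all be computed from $(\x,\y)$ within the stated time. Checking each member of $\Lambda$ yields a solution, by Lemma~\ref{lem:local}. \qed

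\section{Decoding the Views}\label{sec:decode}
In this section we prove Lemma~\ref{lem:decode}. We show that almost all views with many matches lie on a surface of low degree, and that the tests eliminate every component of this surface that is not a vertex.

Let $\mathcal V$ be the space of polynomials in $\F[X,Y,Z]$ of total degree at most $kd$ in $X,Y$ and degree at most $k$ in $Z$. Its dimension exceeds $k^3d^2/2$. For $Q\in\mathcal V$ and a view $\beta=(\tau,\ell,g)$, let $Q|_\beta$ be the univariate polynomial $Q(\ell(t),g(t))$, which has degree at most $2kd$. We say that $\beta$ \emph{lies on} $Q$ if $Q|_\beta\equiv0$. Call $\beta$ \emph{popular} if the views that match it have mass at least $\gamma$.

\begin{lemma}\label{lem:interp}
For each time $\tau$ we can compute a nonzero $Q_\tau\in\mathcal V$ such that the popular views of time $\tau$ that do not lie on $Q_\tau$ have mass at most $\gamma\mu_\tau$. Here $\mu_\tau$ is the mass of all views of time $\tau$.
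\end{lemma}
\begin{proof}
Assume $\mu_\tau>0$. For a subspace $U\subseteq\mathcal V$, let $r_U(\beta)\le3kd$ be the dimension of $\{Q|_\beta:Q\in U\}$. Put
\[
\Phi(U)=\sum_\beta\mu(\beta)\,2^{r_U(\beta)},
\]
summed over the popular $\beta$ of time $\tau$ with $r_U(\beta)>0$. For a view $\alpha$, let $U_\alpha=\{Q\in U:Q|_\alpha\equiv0\}$. This has codimension at most $3kd$ in $U$.

Draw $\alpha$ with probability proportional to $\mu$. Fix a term $\beta$ of the sum, and some $Q\in U$ with $Q|_\beta\not\equiv0$. The zeros of $Q|_\beta$ form a point test. So with probability at least $\gamma-\eta\ge\gamma/2$, the view $\alpha$ matches $\beta$ at a point where $Q|_\beta$ is nonzero. The restriction to $\beta$ of every member of $U_\alpha$ vanishes at that point. In this event $r_{U_\alpha}(\beta)<r_U(\beta)$, and the term is at least halved. No term ever increases, so some $\alpha$ in the support of $\mu$ satisfies $\Phi(U_\alpha)\le(1-\gamma/4)\Phi(U)$.

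Start from $U=\mathcal V$ and repeat this step $\lceil16kd/\gamma\rceil$ times. At the end,
\[
\Phi(U)\le2^{3kd}\exp(-4kd)\,\mu_\tau\le\gamma\mu_\tau .
\]
The codimension of $U$ is at most $51k^2d^2/\gamma<k^3d^2/2$. So $U$ has a nonzero element, which we take as $Q_\tau$.
\end{proof}

\begin{lemma}\label{lem:hensel}
Let $G\in\mathcal V$ be irreducible and involve $Z$. Suppose that $G$ is not a scalar multiple of $Z-W$ for any $W\in\F[X,Y]$ of degree at most $d$. Then some curve test hits all views that lie on $G$.
\end{lemma}
\begin{proof}
It suffices to find a line $\ell$ such that $G(\ell(t),g(t))\not\equiv0$ for every $g$ of degree at most $d$. The restriction of $G$ to $\ell$ is then the required test.

Since $q>k$ and $G$ is irreducible, the resultant of $G$ and $\partial G/\partial Z$ with respect to $Z$ is a nonzero polynomial in $X,Y$. Its degree is at most $2k^2d<q$, so it is nonzero at some point $o\in\F^2$. Then $G(o,Z)$ has at most $k$ roots in $\F$, and they are all simple. By Hensel's lemma, each root $z_j$ extends to a unique formal power series $\Psi_j$ around $o$ with $\Psi_j(o)=z_j$ and $G(X,Y,\Psi_j)=0$. Let $W_j$ be its truncation to total degree $d$.

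Let $\ell$ be a line through $o$, and let $g$ of degree at most $d$ satisfy $G(\ell(t),g(t))\equiv0$. The value of $g$ at $o$ is some $z_j$. By uniqueness of the lift in one variable, $g=\Psi_j|_\ell$, and hence $g=W_j|_\ell$. If all $q+1$ lines through $o$ had such a $g$, then for some $j$ the polynomial $G(X,Y,W_j)$ would vanish on more than $2kd$ lines. Its degree is at most $2kd$, so it would be zero. Then $Z-W_j$ would divide $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
At most $1/\gamma$ times $\tau$ have a popular view. For each of them, factor $Q_\tau$. For a fixed number of variables this takes deterministic time polynomial in $q$ and the degree \cite{Len85}. Let $\Lambda$ consist of the vertices $(\tau,W)$ such that $Z-W$ divides $Q_\tau$. Then $|\Lambda|\le k/\gamma$.

A view that lies on $Q_\tau$ lies on one of its irreducible factors. The factors that do not involve $Z$ vanish on at most $kd$ lines in total, so a single point test hits all views on them. At most $k$ factors involve $Z$. For each one that does not give a member of $\Lambda$, a single test hits all views of time $\tau$ on it, by Lemma~\ref{lem:hensel} or Lemma~\ref{lem:tests}(2). Together with Lemma~\ref{lem:interp}, this shows that the popular views that are not views of a member of $\Lambda$ have mass at most $\gamma+(k+1)\eta/\gamma=2\gamma$.

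Pairs that contain such a view have mass at most $4\gamma$. Matching pairs that contain an unpopular view have mass at most $2\gamma$. In any remaining matching pair $(\alpha,\beta)$, the view $\beta$ is a view of some $(\tau,W)\in\Lambda$. If $\alpha$ is not a view of the same vertex, then it agrees with $W$ on at most $d$ points of its line, and the line of $\beta$ contains one of them. For fixed $\alpha$ there are at most $k$ choices of $W$, so such $\beta$ have mass at most $k\eta\le\gamma$. The total is at most $7\gamma$.
\end{proof}

\section{Discussion}
Under the exponential-time hypothesis for PPAD, a $\frac1{18}$-WSNE of a bimatrix game cannot be found substantially faster than by searching over logarithmic supports. The polynomial-time threshold therefore lies between $1/18$ and $1/2$. We close with three directions for future work.
\begin{itemize}
\item Determine the threshold. The path game tolerates errors of about $1/9$ of its own payoff range. The rest of the loss comes from rewarding tests and from the cheating that remains. Our constants are not fully optimized, and either part could be improved on its own.
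\item Obtain a comparable constant for $\eps$-Nash equilibria. Lemma~\ref{lem:path} finds one supported action with large regret, and this action may have small probability. A quantitative version for average regret would avoid the quadratic loss of the generic conversion.
\item Extend the bound to win-lose games. The graded strength of a list uses many payoff values, and we do not know how to round them to $\{0,1\}$ without weakening Lemma~\ref{lem:wild}.
\end{itemize}

\end{document}
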